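\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The Rankin--Selberg problem]{The Rankin--Selberg problem for cusp forms of arbitrary weight and multiplier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we lower the Rankin--Selberg exponent from $3/5$ to $16/27$ for all vector-valued holomorphic cusp forms for $\SL(2,\Zz)$ of real weight and unitary multiplier. No Euler product is assumed. It follows that the Fourier coefficients of a cusp form of weight $k$ for a non-congruence subgroup are $O(n^{k/2-11/54+\epsilon})$, which improves the classical bound $O(n^{k/2-1/5})$.
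\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic cusp form for $\SL(2,\Zz)$ of real weight $k>0$, with values in a finite-dimensional Hermitian space and with a unitary multiplier system $\upsilon$. Thus $f(\gamma z)=(cz+d)^k\upsilon(\gamma)f(z)$ if $\gamma$ has bottom row $(c,d)$, and
\[
f(z)=\sum_{\nu>0}b(\nu)\nu^{(k-1)/2}e(\nu z),
\]
where $\nu$ lies in finitely many classes modulo $1$. The Rankin--Selberg problem asks for the least $\theta$ such that
\begin{equation}\label{RS}
\sum_{\nu\le x}|b(\nu)|^2=c_fx+O_{f,\epsilon}(x^{\theta+\epsilon}).
\end{equation}

The exponent $\theta=3/5$ is due to Rankin \cite{Rankin} and Selberg \cite{Selberg40}; see \cite{Selberg65} for general multipliers. For Hecke eigenforms of level one, it stood until Huang \cite{Huang} obtained $\theta=3/5-1/560$. Dasgupta, Leung, and Young \cite{DLY} have since reached $\theta=4/7$ for these forms.

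Both works factor the Rankin--Selberg series as $\zeta(s)L(s,\mathrm{Sym}^2f)$ and use the automorphy of $\mathrm{Sym}^2f$ on $\mathrm{GL}(3)$. No such factorization is available for general forms of half-integral weight or for non-congruence subgroups. As far as we know, $3/5$ is still the best exponent in print in these cases. For non-congruence subgroups it is also the source of the best bound for individual coefficients, since Deligne's theorem does not apply.

\subsection{Statement of results}

Our main theorem holds for every $f$ as above.

\begin{thm}\label{main}
The formula \eqref{RS} holds with $\theta=16/27=3/5-1/135$.
\end{thm}

In particular $|b(\nu)|\ll\nu^{8/27+\epsilon}$. If $g$ is a cusp form for a subgroup of finite index, with coset representatives $\gamma_i$, then $f=(g|_k\gamma_i)_i$ has a unitary multiplier. This gives the following bound.

\begin{cor}
Let $g$ be a holomorphic cusp form of weight $k>0$ and unitary multiplier for a subgroup of finite index in $\SL(2,\Zz)$. Then its $n$-th Fourier coefficient at any cusp is $O_{g,\epsilon}(n^{k/2-11/54+\epsilon})$.
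\end{cor}

Separating even and odd indices turns a form in Kohnen's plus space into a form for a two-dimensional Weil representation (cf.\ \cite[\S5]{EZ}). Hence we also have:

\begin{cor}
Let $\sum c(n)e(nz)$ be a cusp form of half-integral weight $k$ in the plus space for $\Gamma_0(4)$. Then, for a constant $c_0$,
\[
\sum_{n\le x}|c(n)|^2n^{1-k}=c_0x+O(x^{16/27+\epsilon}).
\]
\end{cor}

We deduce Theorem \ref{main} from a bound for an exponential sum, which is non-trivial once $N>K^{4/3+\epsilon}$. Inert functions are defined in \S\ref{sec:stat}.

\begin{thm}\label{twist}
Let $K\ge2$ and $0<N\le K^{17/11}$. Let $V$ be inert and supported in a fixed compact subset of $(0,\infty)$. Then
\[
\mathcal S(N,K)=\sum_{\nu}|b(\nu)|^2V(\nu/N)e\big(K(\nu/N)^{1/4}\big)\ll K^{2/7+\epsilon}N^{11/14}.
\]
\end{thm}

\subsection{Remarks on the works of Huang--Sun--Zhang and Bernstein--Reznikov}

Sums of this shape were studied for Hecke eigenforms by Huang, Sun, and Zhang \cite{HSZ}, using the delta method in the manner of Munshi \cite{Munshi}. We start in the same way. Their bound $K^{2/5}N^{3/4+\epsilon}$ is non-trivial for $N>K^{8/5+\epsilon}$, whereas the Rankin--Selberg problem needs $N$ near $K^{3/2}$.

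We also require a mean-square bound for shifted convolution sums, of the kind studied by Jutila \cite{Jutila}. Our proof in \S\ref{sec:shift} uses the method of Bernstein and Reznikov \cite{BR99,BR04}: positivity of an invariant Hermitian form, and thickening of a closed horocycle. The estimate \eqref{dm} is an analogue of their mean-value bound and of Good's \cite{Good}. Closely related $L^4$-estimates occur in \cite{BJN} and \cite{Boot}.

\subsection{Method of the paper}

Smoothing \eqref{RS} over an interval of length $x/K$ and applying the functional equation leads to the shorter sum $\mathcal S(N,K)$, with $N\asymp K^4/x$. The trivial bound for it gives $\theta=3/5$.

Write $N=KR^2$. In the typical range, the delta method and the Voronoi formula turn $\mathcal S(N,K)$ into
\[
\frac{R}{\sqrt K}\sum_{r\asymp R}\ \sum_{\substack{n,n'\asymp K\\ n\equiv n'\,(r)}}\langle b(n),b(n')\rangle\, e\bigg(\frac{C_r}{\sqrt{n'}\pm\sqrt n}\bigg),\qquad C_r\asymp K^{3/2}.
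\]
The large sieve only recovers the trivial bound $N$. It is wasteful here, because the phase has size $K$ while a residue class contains only $K/R$ terms.

We therefore apply van der Corput differencing and Poisson summation twice, with dual variables $j\ll J$ and $j'\ll J^2$. What remains is a combination of shifted convolution sums, weighted by a sum over $r$, $j$ and $j'$.

The main point is that this weight has square-root cancellation in mean square in all three variables. The modulus $r$ must divide the shift, and the phase depends on $j$ and $j'$ almost only through $jj'$. The resulting bound is
\[
N\big(J^{-1/2}+(J^3K/R^6)^{1/8}\big),
\]
and optimizing $J$ gives Theorem \ref{twist}.

\subsection{Strength of our results}

The form $\eta(z)^3$ has $|b(\nu)|^2\asymp\nu^{1/2}$ infinitely often, so $\theta\ge1/2$ is necessary in our generality. We do not determine the least admissible $\theta$. For Hecke eigenforms of level one, the exponent $4/7$ of \cite{DLY} is smaller than ours.

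\section{Preliminaries}

Implied constants may depend on $f$ and $\epsilon$, and the value of $\epsilon$ may change at each occurrence. We write $a\lle a'$ for $a\ll K^\epsilon a'$. A quantity is \emph{negligible} if it is $O(K^{-B})$ for every $B$. The letter $c$ denotes a small positive constant.

\subsection{The Rankin--Selberg series}

The vector $b(\nu)$ lies in the $e(\nu)$-eigenspace of the unitary operator attached to $z\mapsto z+1$. Therefore
\begin{equation}\label{orth}
\langle b(\nu),b(\nu')\rangle=0\quad\text{unless}\quad\nu-\nu'\in\Zz.
\end{equation}
Arguments of $b$ run over the positive elements of the relevant classes modulo $1$, and $n\equiv n'\,(r)$ means $n-n'\in r\Zz$. Since $y^{k/2}|f(x+iy)|$ is bounded, Parseval's identity gives
\begin{equation}\label{Hecke}
\sum_{\nu\le X}|b(\nu)|^2\ll X.
\end{equation}

Put
\[
\mathcal D(s)=\zeta(2s)\sum_\nu|b(\nu)|^2\nu^{-s}=\sum_\mu\beta(\mu)\mu^{-s},\qquad \beta(\mu)=\sum_{m^2\nu=\mu}|b(\nu)|^2.
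\]
The function $y^k|f|^2$ is $\SL(2,\Zz)$-invariant, so it can be unfolded against the Eisenstein series. This shows that $\mathcal D(s)$ is holomorphic apart from a simple pole at $s=1$, has polynomial growth in vertical strips, and that
\begin{equation}\label{FE}
(2\pi)^{-2s}\Gamma(s)\Gamma(s+k-1)\mathcal D(s)\quad\text{is invariant under } s\mapsto1-s.
\end{equation}

\subsection{The Voronoi formula and the delta symbol}

Let $\gamma\in\SL(2,\Zz)$ have upper left entry $a$ and bottom row $(q,d)$, with $q>0$. For $W\in C_c^\infty(0,\infty)$ we have
\begin{multline}\label{Vor}
\sum_\nu b(\nu)e\Big(\frac{a\nu}q\Big)W(\nu)\\
=\frac{2\pi i^k}{q}\upsilon(\gamma)\sum_nb(n)e\Big(-\frac{dn}q\Big)\int_0^\infty W(y)J_{k-1}\Big(\frac{4\pi\sqrt{ny}}q\Big)dy.
\end{multline}
As in \cite{DI}, this follows from $f(a/q+iy/q)=(i/y)^k\upsilon(\gamma)f(-d/q+i/(qy))$, for instance by Mellin inversion.

We use the delta symbol of \cite{DFI} in the form of \cite[Theorem 1, Lemma 5]{HB}, multiplied by a smooth cutoff. For $R\ge2$ there are smooth functions $\delta_q$, supported in $[-R^2/2,R^2/2]$, such that for $h\in\Zz$ and all $j,B\ge0$,
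\begin{equation}\label{delta}
\mathbf 1_{h=0}=\sum_{q\le R}\ \sideset{}{^*}\sum_{a\,(q)}e\Big(\frac{ah}q\Big)\delta_q(h),\qquad
\delta_q^{(j)}(y)\ll\frac1{(qR)^{j+1}}\Big(1+\frac{|y|}{qR}\Big)^{-B}.
\end{equation}

\subsection{Stationary phase}\label{sec:stat}

Consider smooth functions of variables $x_i$, each confined to a dyadic range. A function $W$ is \emph{inert} if $\prod_i(x_i\partial_i)^{a_i}W\lle1$ for all $a_i\ge0$. We write $\phi=O^*(E)$ if $\prod_i(x_i\partial_i)^{a_i}\phi\ll E$ for all $a_i\ge0$. The next lemma follows from \cite[\S8]{BKY} and \cite[Lemma 3.1]{KPY} by a partition of unity.

\begin{lem}\label{stat}
Let $W(t,\mathbf x)$ be inert and supported on $t\asymp t_0$. Let $\phi=O^*(E)$ be real on a fixed enlargement of the support, with $E\ge K^c$. Put $I=\int We(\phi)dt$.

{\rm(i)} If $|t\partial_t\phi|\gg E$, then $I\ll t_0E^{-B}$ for every $B$.

{\rm(ii)} Suppose that $|t\partial_t\phi|+|t^2\partial_t^2\phi|\gg E$ and that there is at most one stationary point $t(\mathbf x)$. Then
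\[
I=t_0E^{-1/2}W^*(\mathbf x)e\big(\phi(t(\mathbf x),\mathbf x)\big)+O(t_0E^{-B}),
\]
where $W^*$ is inert and vanishes unless $(t(\mathbf x),\mathbf x)$ is in the support of $W$.
\end{lem}

\subsection{Van der Corput's inequality}

Fix a real $w\in C_c^\infty(\Rr)$ of integral $1$, and let $\omega(x)=\int w(x+y)w(y)dy$.

\begin{lem}\label{vdC}
Suppose that $M(n,n')$ is supported on $n'\ll X'$ and, for each $n'$, on an interval of $n$ of length $O(L)$. Then for $0<H\ll L$,
\begin{multline*}
\bigg|\sum_{n\equiv n'\,(r)}\langle b(n),b(n')\rangle M(n,n')\bigg|^2\\
\ll\frac{X'L}{H}\sum_{n_1\equiv n_2\,(r)}\langle b(n_1),b(n_2)\rangle\,\omega\Big(\frac{n_1-n_2}H\Big)\sum_{n'\equiv n_1\,(r)}M(n_1,n')\overline{M(n_2,n')}.
\end{multline*}
\end{lem}

\begin{proof}
Insert $1=\int w(n/H-y)dy$. For each $n'$, the variable $y$ is confined to an interval of length $O(L/H)$. Apply Cauchy--Schwarz in $(n',y)$, use \eqref{Hecke}, and open the square.
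\end{proof}

\section{Initial steps}

\subsection{Applying the functional equation}

We first deduce Theorem \ref{main} from Theorem \ref{twist}. Let $K_0=x^{11/27-\epsilon}$. Choose a smooth $w_0$ with $0\le w_0\le1$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+1/K_0$, and with $w_0^{(j)}\ll K_0^j$. Its Mellin transform has a simple pole at $0$, and for $|t|\ge1$,
\[
(t\partial_t)^j\widetilde w_0(-\epsilon+it)\ll|t|^{-1}(1+|t|/K_0)^{-B}.
\]
With $\kappa=\operatorname{Res}_{s=1}\mathcal D(s)$, a contour shift gives
\[
\sum_\mu\beta(\mu)w_0(\mu/x)=\kappa x+O(x/K_0)+\frac1{2\pi i}\int_{(-\epsilon)}\mathcal D(s)\widetilde w_0(s)x^sds.
\]

By \eqref{FE} and Stirling's formula, for $s=-\epsilon+it$ and large $t>0$,
\[
\mathcal D(s)=O^*(t^{2+4\epsilon})\Big(\frac t{2\pi e}\Big)^{-4it}\sum_\mu\beta(\mu)\mu^{s-1}.
\]
Negative $t$ give the complex conjugate. The range $|t|\ll x^{1/5}$ contributes $O(x^{2/5+\epsilon})$, and $|t|\gg x^{11/27-\epsilon/2}$ may be discarded.

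Split the rest smoothly into ranges $t\asymp K$, and apply Lemma \ref{stat} for each $\mu$. The stationary point is $t=2\pi(x\mu)^{1/4}$ and the resulting phase is $e(4(x\mu)^{1/4})$. Thus, with $N=K^4/(256x)$ and an inert $V$, such a range contributes
\[
\frac{K^{3/2}}N\sum_{m\ge1}\mathcal S(N/m^2,K).
\]
Since $K\le x^{11/27}$, we have $N\le K^{17/11}$. By Theorem \ref{twist} the last expression is
\[
\lle K^{25/14}N^{-3/14}\ll K^{13/14}x^{3/14}\le x^{16/27}.
\]

As $\beta(\mu)\ge0$, the sharp sum lies between the smooth sums at $x/(1+1/K_0)$ and at $x$. Hence $\sum_{\mu\le x}\beta(\mu)=\kappa x+O(x^{16/27+\epsilon})$. Since $16/27>1/2$, M\"obius inversion gives Theorem \ref{main} with $c_f=\kappa/\zeta(2)$.

\subsection{Applying the Voronoi formula}

The rest of the paper proves Theorem \ref{twist}. Define $R$ and $Z$ by
\begin{equation}\label{RZ}
N=KR^2,\qquad Z^{14}=R^6/K.
\end{equation}
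We must show that $\mathcal S(N,K)\lle N/Z$. By \eqref{Hecke} we may assume that $Z\ge1$ and that $K$ is large. Together with $N\le K^{17/11}$ this gives
\begin{equation}\label{Rlarge}
R\ge K^{1/6},\qquad R\ge Z^6.
\end{equation}

Write $|b(\nu)|^2=\sum_{\nu'}\langle b(\nu),b(\nu')\rangle\mathbf 1_{\nu=\nu'}$ and insert \eqref{delta}, as we may by \eqref{orth}. Apply \eqref{Vor} to both $\nu$ and $\nu'$. The unitary factors $i^k\upsilon(\gamma)$ cancel, and the sum over $a$ becomes a Ramanujan sum:
\[
\mathcal S(N,K)=\sum_{q\le R}\sum_{n,n'}\langle b(n),b(n')\rangle\,c_q(n-n')I_q(n,n'),
\]
where $I_q(n,n')$ is
\[
\frac{4\pi^2}{q^2}\iint V\Big(\frac yN\Big)e\Big(\frac{Ky^{1/4}}{N^{1/4}}\Big)\delta_q(y-y')J_{k-1}\Big(\frac{4\pi\sqrt{ny}}q\Big)J_{k-1}\Big(\frac{4\pi\sqrt{n'y'}}q\Big)dy\,dy'.
\]

Both Bessel functions have argument $\gg\sqrt K$, so we may write $J_{k-1}(4\pi z)=\sum_\pm O^*(z^{-1/2})e(\pm2z)$. Put
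\[
u=\pm\sqrt n,\qquad v=\pm\sqrt{n'},\qquad\Delta=v-u,
\]
and substitute $\sqrt{y'}=\sqrt y-z$. For each of the four choices of sign, the phase is
\[
K(y/N)^{1/4}-2\Delta\sqrt y/q+2vz/q.
\]
By \eqref{delta}, the weight is smooth and rapidly decaying in $z$ at the scale $q/\sqrt K$. So the $z$-integral is inert in $y$ and $v$, and decays rapidly in $|v|/\sqrt K$. Lemma \ref{stat} for the $y$-integral then gives, up to errors whose total is negligible,
\[
I_q(n,n')=\sum_{\pm,\pm}\frac R{q|uv|^{1/2}}W(u,v,\Delta)e\Big(\frac C\Delta\Big),\qquad C=\frac{qK^2}{8\sqrt N}.
\]
Here $W$ is inert, uniformly in $q$, and is supported on $\Delta\asymp q\sqrt K/R$, $\Delta>0$ and $|u|,|v|\lle\sqrt K$.

The involution $(u,v)\mapsto(-v,-u)$ fixes $\Delta$ and sends $\sigma=u/\Delta$ to $-1-\sigma$. It replaces $b$ by $\overline b$, which affects none of the estimates below. After a smooth partition in $\sigma$ we may therefore assume
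\begin{equation}\label{sigma}
\sigma=u/\Delta\ge-3/5.
\end{equation}
Then $v=u+\Delta\asymp|u|+\Delta$, and $W$ is inert as a function of $(u,\Delta)$.

Next write $c_q(h)=\sum_{q=mr,\ r\mid h}\mu(m)r$. Fix $m$ and the sign of $u$, and localize dyadically to $r\asymp\rho$ and, smoothly, to $|u|\asymp S$. Put
\[
D=m\rho\sqrt K/R,\qquad T=S+D,\qquad X=S^2,\qquad F=KS/T.
\]
Then $\Delta\asymp D$, $v\asymp T$ and $C\asymp KD$. Also $m\rho\ll R$ and $1\ll S\le T\lle\sqrt K$. Define
\[
B_r=\sum_{n\equiv n'\,(r)}\langle b(n),b(n')\rangle M(n,n'),\qquad M(n,n')=W(u,\Delta)e(\Phi(n,n')),
\]
where $\Phi(n,n')=C/\Delta$. The contribution of this piece to $\mathcal S(N,K)$ is
\begin{equation}\label{piece}
\ll\frac{N\mathcal B}{mY},\qquad\text{where}\quad\mathcal B=\frac1\rho\sum_{r\asymp\rho}\frac{|B_r|}{ST\sqrt F},\quad Y=\frac{R\sqrt K}{\rho S}.
\end{equation}
The parameter $Y$ is $\asymp1$ in the typical range. In general
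\begin{equation}\label{Y}
Y\gge R/\rho\gg m,\qquad Y\gg m\sqrt K/S.
\end{equation}
Summing \eqref{piece} over $m$ and the dyadic ranges, we see that Theorem \ref{twist} follows from the next proposition.

\begin{prop}\label{mustprove}
We have $\mathcal B\lle Y/Z$.
\end{prop}

\subsection{The large sieve bound}

We shall use the following scales:
\begin{equation}\label{scales}
\begin{gathered}
L=\frac{S^2D}T,\qquad U=\frac{TD}\rho,\qquad R_1=\frac FU=\frac{\sqrt KSR}{mT^2},\qquad R_2=\frac{K\rho}{SD}=\frac{\sqrt KR}{mS},\\
H_1=\frac L{R_1},\qquad A=\frac{H_1}\rho=\frac U{R_2}=\frac{STm^2}{R^2},\qquad H_2=\frac{H_1}{R_2}=\frac{Am}Y.
\end{gathered}
\end{equation}
By \eqref{Y},
\begin{equation}\label{lower}
R_2\ge R_1\gge R/Y,\qquad R_2\gge1,\qquad K/(RY)^2\ll A\lle Km^2/R^2.
\end{equation}

Note that $L\asymp S\min(S,D)$. If $n'$ is fixed, then $n$ lies in an interval of length $O(L)$, and moving $n$ by $h$ changes $u$ and $\Delta$ by factors $1+O(|h|/L)$. Since $\partial_n\Phi=C/(2u\Delta^2)$, we have for $|h|\le cL$
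\begin{equation}\label{diff}
\Phi(n,n')-\Phi(n-h,n')=\frac{Ch}{2u\Delta^2}\big(1+O^*(|h|/L)\big).
\end{equation}
This has size $F|h|/L=U|h|/H_1=R_2|h|/\rho$.

\begin{lem}\label{LS}
We have $\mathcal B\lle1+(Y/R)^{1/2}$.
\end{lem}

\begin{proof}
Restrict $n$ to one class modulo $r$ and to an interval of length $cL$, with centre $n_*$. Put $g(y)=e(-\Phi(n_*,y))\sum_nb(n)M(n,y)$. By \eqref{diff} and two integrations by parts,
\[
\int M(n,y)\overline{M(n-h,y)}\,dy\lle TD(1+R_2|h|/\rho)^{-2}.
\]
As $r\mid h$ and $R_2\gge1$, we get $\int|g|^2\lle TD\sum|b(n)|^2$. Differentiating $g$ multiplies the amplitudes by $F/(TD)$, up to inert factors. Gallagher's inequality \cite{Gallagher} now bounds the sum over $n'$ in our class:
\[
\sum_{n'}|g(n')|^2\le\frac1r\int|g|^2+2\int|g||g'|\lle(U+F)\sum|b(n)|^2.
\]
Each $n'$ meets $O(1)$ of the intervals. By Cauchy--Schwarz and \eqref{Hecke}, $B_r\lle ST\sqrt{F+U}$. Finally $U/F=1/R_1\lle Y/R$.
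\end{proof}

This proves Proposition \ref{mustprove} when $Y\gge Z$. In the remaining case we set
\begin{equation}\label{J}
J=K^{-\epsilon}(Z/Y)^2\ge1,
\end{equation}
where this $\epsilon$ is a large multiple of the previous ones. From \eqref{RZ}, \eqref{Rlarge} and \eqref{lower} we get $A\gg R^{5/3}/Y^2$, and hence
\begin{equation}\label{cond}
J^3\le R_1,\qquad J^4\le A,\qquad R_1,\,A,\,U\ge K^c.
\end{equation}

\section{Results on shifted convolution sums}\label{sec:shift}

Fix $V_0\in C_c^\infty(0,\infty)$ and put $\alpha(\nu)=b(\nu)V_0(\nu/X)$. For $\ell\in\Zz$ define
\[
\mathcal A(\ell,\vartheta)=\sum_n\langle\alpha(n+\ell/2),\alpha(n-\ell/2)\rangle\,e(n\vartheta).
\]

\begin{prop}\label{var}
For $X\ge1$, $\sqrt X\le\Lambda\le X$ and $\Theta>0$,
\[
\sum_{|\ell|\le\Lambda}\int_{-\Theta}^\Theta|\mathcal A(\ell,\vartheta)|^2d\vartheta\ll X(1+\Lambda\Theta).
\]
\end{prop}

The other notation of this section is local to it.

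\subsection{Reduction to an additive energy}

Let
\[
c_\vartheta(\nu)=\sum_{\nu_1+\nu_2=\nu}\alpha(\nu_1)\otimes\alpha(\nu_2)\,e^{-\pi(\nu_1-\nu_2)^2/2\Lambda^2}e\big(\vartheta(\nu_1-\nu_2)/2\big).
\]
Opening the square, evaluating the Gaussian integral and using \eqref{orth}, we find
\[
\Lambda\sum_\ell e^{-\pi\ell^2/\Lambda^2}e(\vartheta_2\ell)\int e^{-\pi\Lambda^2(\vartheta-\vartheta_1)^2}|\mathcal A(\ell,\vartheta)|^2d\vartheta=\sum_\nu\langle c_{\vartheta_2+\vartheta_1}(\nu),c_{\vartheta_2-\vartheta_1}(\nu)\rangle.
\]
The case $\vartheta_1=0$ shows that $\|c_{\vartheta}\|\le\|c_0\|$ for all $\vartheta$. The case $\vartheta_2=0$ then shows that any $\vartheta$-interval of length $1/\Lambda$ contributes $O(\|c_0\|^2/\Lambda)$ in Proposition \ref{var}. So it suffices to prove
\begin{equation}\label{energy}
\|c_0\|^2\ll X\Lambda.
\end{equation}

\subsection{An invariant Hermitian form}

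Let $G=\SL(2,\Rr)$ and $\Gamma=\SL(2,\Zz)$. Write $n(x)$ and $\bar n(x)$ for the upper and lower unipotent matrices, and $a(y)=\mathrm{diag}(y^{1/2},y^{-1/2})$.

Let $\pi_k$ be the unitary representation of lowest weight $k$ of the universal cover of $G$, in its Kirillov model $L^2(\Rr_+,dy/y)$. Its lowest weight vector is $y^{k/2}e^{-2\pi y}$. The Lie algebra acts by differential operators of order at most two, and the functions in $C_c^\infty(\Rr_+)$ are smooth vectors.

The form $f$ gives a continuous equivariant map $W\mapsto F_W$ from smooth vectors to bounded automorphic functions with multiplier $\upsilon$ (cf.\ \cite{BR02}), with
\[
F_W(n(x)a(y))=\sum_\nu b(\nu)\nu^{-1/2}W(\nu y)e(\nu x).
\]
Extend it to $\pi_k\otimes\pi_k$ by $F_{W_1\otimes W_2}(g)=F_{W_1}(g)\otimes F_{W_2}(g)$. By continuity this defines $F_W$ for all $W\in C_c^\infty(\Rr_+^2)$. Let $\|F_W\|$ be the norm of $|F_W|$ in $L^2(\Gamma\backslash G)$.

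Use the coordinates $y=y_1+y_2$ and $t=(y_1-y_2)/y$ on $\Rr_+^2$. Let $P_m$ be the Jacobi polynomial with parameters $(k-1,k-1)$, and let $e_m$ be $(1-t^2)^{k/2}P_m(t)$, normalized in $L^2(dt/(1-t^2))$. We have
\[
\pi_k\otimes\pi_k=\bigoplus_{m\ge0}\pi_{2k+2m},
\]
where the $m$-th summand consists of the functions $\chi(y)e_m(t)$; see \cite{KV}. Its lowest weight vector $y^{k+m}e^{-2\pi y}e_m(t)$ corresponds to the $m$-th Rankin--Cohen bracket.

The summands are irreducible and pairwise inequivalent, and $\|F_W\|^2$ is an invariant form. So there are constants $d_m\ge0$ such that
\begin{equation}\label{Schur}
\|F_W\|^2=\sum_{m\ge0}d_m\|W_m\|^2,
\end{equation}
where $W_m$ is the $m$-th component of $W$. Indeed, this is Schur's lemma for finite sums of weight vectors, and the general case follows by truncating in the weight.

We claim that
\begin{equation}\label{dm}
\sum_{m\le M}d_m\ll M\qquad(M\ge1).
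\end{equation}
Fix a non-zero $\chi\ge0$ in $C_c^\infty(\Rr_+)$, and take $W=\chi(y_1)\chi(\lambda y_2)$ with $\lambda=M^2/c$. Both factors are translates of $\chi$, so $F_W$ is bounded independently of $\lambda$. On the support of $W$ we have $1-t\asymp1/\lambda$. Hence for $M\le m\le2M$,
\[
P_m(t)/P_m(1)={}_2F_1\big(-m,m+2k-1;k;(1-t)/2\big)\ge1/2.
\]
The orthonormal Jacobi polynomial has value $\asymp m^{k-1/2}$ at $1$ \cite[(4.1.1), (4.3.3)]{Szego}. Thus $e_m(t)\gg M^{-1/2}$ on the support, and $\|W_m\|^2\gg1/M$. Now \eqref{Schur} gives \eqref{dm} by dyadic summation.

For $M\ge1$, say that $W$ has \emph{width} $1/M$ if it is supported in a fixed compact subset of $\Rr_+^2$ and
\[
\partial_y^i\partial_t^jW\ll M^j(1+M|t|)^{-2}\quad\text{for all }i,j\ge0.
\]
The $e_m$ are uniformly bounded on compact subsets of $(-1,1)$ \cite[Theorem 8.21.8]{Szego}. They are eigenfunctions of a fixed second-order operator, with eigenvalues $-m(m+2k-1)$. Integration by parts gives $\|W_m\|\ll M^{-1}(1+m/M)^{-2}$. By \eqref{Schur} and \eqref{dm},
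\begin{equation}\label{L2}
\|F_W\|^2\ll1/M\quad\text{if $W$ has width }1/M.
\end{equation}

\subsection{Restriction to a horocycle}

Take $M=X/\Lambda\le\sqrt X$ and
\[
W=(y_1y_2)^{1/2}V_0(y_1)V_0(y_2)e^{-\pi M^2(y_1-y_2)^2/2}.
\]
This has width $1/M$, and Parseval's identity gives
\begin{equation}\label{Pars}
X^{-2}\|c_0\|^2=\int_0^1|F_W(n(x)a(1/X))|^2dx.
\end{equation}

Let $\Omega$ be the set of all $n(x)a(y/X)\bar n(z)$ with $0\le x<1$, $1\le y\le2$ and $|z|\le M^{-2}$. Haar measure on $\Omega$ is $\asymp X\,dx\,dy\,dz$. The generator of $a(\cdot)$, and $M^{-2}$ times the generator of $\bar n(\cdot)$, both preserve width $1/M$. By Sobolev's inequality in $(y,z)$, the integral in \eqref{Pars} is therefore bounded by $O(1)$ terms
\[
\frac{M^2}X\int_\Omega|F_{W'}(g)|^2dg,\qquad W'\text{ of width }1/M.
\]

The bottom rows of the elements of $\Omega$ lie in a triangle of area $O(X/M^2)$ with a vertex at the origin. Such a triangle contains $O(1+X/M^2)$ primitive vectors of any unimodular lattice, because two consecutive ones span a triangle of area at least $1/2$. Hence $\Omega$ covers each point of $\Gamma\backslash G$ at most $O(X/M^2)$ times. By \eqref{L2}, the integral in \eqref{Pars} is $O(1/M)$. This proves \eqref{energy} and Proposition \ref{var}.

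\section{Differencing and Poisson summation}

We return to $B_r$, under the conditions \eqref{cond}.

\subsection{The first step}

Apply Lemma \ref{vdC} with $X'=T^2$ and $H=JH_1$, so that $L/H=R_1/J$. Write $n_1=n$ and $n_2=n-h$. Poisson summation turns the sum over $n'$ into
\[
\frac1r\sum_{j\in\Zz}\int M(n,n')\overline{M(n_2,n')}\,e\Big(-\frac{j(n'-n_2)}r\Big)dn'.
\]
Substitute $n'=(u+\Delta)^2$. The integral, divided by $r$, has length $\asymp U$. By \eqref{diff}, apart from the constant $-jh/r$, the phase is
\[
\frac{Ch}{2u\Delta^2}\big(1+O^*(|h|/L)\big)-\frac{j\Delta(2u+\Delta)}r.
\]
Applying $\Delta\partial_\Delta$ to the two terms gives quantities of sizes $U|h|/H_1$ and $U|j|$. If $h\ne0$, the first is $\gg R_2$.

The term $h=j=0$ is $\lle U$. By Lemma \ref{stat}(i), every other term is negligible unless $0<|j|\ll J$, $|h|\asymp|j|H_1$, and $h/u$ has the sign of $-j$. In that case the two terms contribute with the same sign to the second derivative, so Lemma \ref{stat}(ii) applies. The stationary point $\Delta=\Delta(n,h,j)$ satisfies
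\begin{equation}\label{h}
h=-\frac{2jP}{Cr}\big(1+O^*(|j|/R_1)\big),\qquad P=u\Delta^3(u+\Delta).
\end{equation}

Let $\Phi_j(n,n_2)$ be the stationary value of $\Phi(n,n')-\Phi(n_2,n')-j(n'-n_2)/r$. Differentiating at the stationary point, we obtain the exact formula
\begin{equation}\label{envelope}
\partial_n\Phi_j(n,n_2)=\frac C{2u\Delta^2}.
\end{equation}
With an inert $W_1$ supported on $|h|\asymp|j|H_1$, put
\[
E_{r,j}=\sum_{n\equiv n_2\,(r)}\langle b(n),b(n_2)\rangle\,W_1(n,n-n_2,j)\,e(\Phi_j(n,n_2)).
\]
We have shown that
\[
|B_r|^2\lle\frac{T^2R_1}J\Big(UX+\sum_{0<|j|\ll J}(U/|j|)^{1/2}|E_{r,j}|\Big).
\]
Since $UR_1=F$, H\"older's inequality yields
\begin{equation}\label{step1}
\mathcal B^4\lle\frac1{J^2}+\frac1{\rho J}\sum_{r\asymp\rho}\ \sum_{0<|j|\ll J}\frac{|E_{r,j}|^2}{|j|UX^2}.
\end{equation}

\subsection{The second step}

Apply Lemma \ref{vdC} to $E_{r,j}$, with $n_2$ in the role of $n'$. The parameters $X'$, $L$, $H$ of the lemma are now $X$, $|j|H_1$, $J^2|j|H_2$. Call the two copies of the first variable $n\pm\ell/2$, so that $r\mid\ell$, and write $n_2=n-h$. Note that $|\ell/h|\ll J^2/R_2\le K^{-c}$.

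Poisson summation over $n_2\equiv n+\ell/2\ (r)$, with dual variable $j'$, introduces the factor $e(j'h/r)$ and the sign $e(j'\ell/2r)=\pm1$. The resulting integral, divided by $r$, has length $\asymp|j|A$.

By \eqref{sigma} we have $\Delta\partial_\Delta P\asymp P$, so we may use $\Delta=\Delta(n,h,j)$ in place of $h$ as the variable of integration. We expand $\Phi_j(n+\ell/2,n_2)-\Phi_j(n-\ell/2,n_2)$ in $\ell$; the quadratic term cancels. By \eqref{h} and \eqref{envelope}, the phase is
\begin{equation}\label{phase2}
\frac{C\ell}{2u\Delta^2}\big(1+O^*(\ell^2/h^2)\big)-\frac{2jj'P}{Cr^2}\big(1+O^*(|j|/R_1)\big).
\end{equation}
Its two terms have sizes $A|\ell|/H_2=R_2|\ell|/\rho$ and $A|jj'|$. Without the $O^*$-terms, its derivative in $\Delta$ is
\begin{equation}\label{P1}
-\frac C{u\Delta^3}\Big(\ell+\frac{2jj'P_1}{C^2r^2}\Big),\qquad P_1=u^2\Delta^5(3u+4\Delta).
\end{equation}
For $\sigma\ge-2/3$ we have $\Delta\partial_\Delta P_1\asymp P_1>0$. So there is at most one stationary point, and it is non-degenerate. The $O^*$-terms are $O^*(K^{-c})$ and do not change this.

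The term $\ell=j'=0$ is $\lle|j|A$. By Lemma \ref{stat}, every other term is negligible unless $0<|j'|\ll J^2$ and $|\ell|\asymp|jj'|H_2$. In that case it equals
\[
\pm|j|A\,(|jj'|A)^{-1/2}\,W_2\,e(\Psi),
\]
up to a negligible error. Here $W_2$ is inert in $(n,\ell,j,j')$, and $\Psi$ is the stationary value of \eqref{phase2}.

The constant in Lemma \ref{vdC} does not depend on $r$ or $j$. We may therefore sum its right-hand side over $r$ and $j$ before taking absolute values. Since $AR_2=U$, \eqref{step1} becomes
\begin{equation}\label{step2}
\mathcal B^4\lle\frac1{J^2}+\frac{|\Sigma|}{\rho J^3X},\qquad\Sigma=\sum_{\ell\ne0}\sum_n\langle b(n+\ell/2),b(n-\ell/2)\rangle\,\mathcal K(n,\ell),
\end{equation}
where
\begin{equation}\label{kernel}
\mathcal K(n,\ell)=\sum_{\substack{r\asymp\rho\\ r\mid\ell}}\ \sum_{0<|j|\ll J}\ \sum_{0<|j'|\ll J^2}\frac{\pm W_2\,e(\Psi)}{(|jj'|A)^{1/2}}.
\end{equation}
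The signs do not depend on $n$.

\subsection{The phase}

Fix $r$ and $\ell$. Confine each of $j$, $j'$ and $n$ to an interval whose endpoints have ratio $1+c$, with $|j|\asymp J_1\ll J$ and $|j'|\asymp J_2\ll J^2$. We call this a \emph{box}, and assume that $W_2$ does not vanish identically on it. Put $\partial=n\partial_n$, and regard $j$ and $j'$ as real variables.

\begin{lem}\label{phase}
On a box we have $\Psi/A=\Psi_0(n,jj')+\mathcal E(n,j,j')$, where
\[
\mathcal E=O^*(J_1J_2/J^2),\qquad\psi(n,\lambda):=\partial_\lambda\Psi_0(n,\lambda)=O^*(1).
\]
Moreover, for $p=1$ or $p=2$, we have $|\partial^p\psi|\gg1$ throughout the box.
\end{lem}

\begin{proof}
Let $A\Psi_0(n,\lambda)$ be the stationary value of $C\ell/(2u\Delta^2)-2\lambda P/(Cr^2)$. For small $c$ the stationary point satisfies $\sigma\ge-2/3$ on the whole box. By \eqref{cond}, the relative errors in \eqref{phase2} are
\[
O^*(J^4/R_2^2+J/R_1)=O^*(J^{-2}).
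\]
As the stationary point is non-degenerate, the implicit function theorem gives the claim for $\mathcal E$.

Next, $A\psi=-2P/(Cr^2)$ at the stationary point, so $\psi=O^*(1)$ and $|\psi|\asymp1$. By \eqref{P1}, $P_1$ stays constant when $n$ varies and $\lambda$ is fixed. Hence
\[
\frac{d\log\Delta}{d\log|u|}=-\frac{9\sigma+8}{15\sigma+24},\qquad\frac{d\log|\sigma|}{d\log|u|}=\frac{24\sigma+32}{15\sigma+24}\asymp1,
\]
and
\[
\frac{2\,\partial\psi}\psi=\frac{2\sigma+1}{\sigma+1}-\frac{3\sigma+4}{\sigma+1}\cdot\frac{9\sigma+8}{15\sigma+24}=\frac{3\sigma^2+3\sigma-8}{(\sigma+1)(15\sigma+24)}.
\]
This tends to $1/5$ at infinity. Its only zero in $\sigma\ge-2/3$ is $(\sqrt{105}-3)/6$, which is simple. On a box $\sigma$ varies by a factor $1+O(c)$. We may thus take $p=2$ near this zero, and $p=1$ elsewhere.
\end{proof}

\section{End game: orthogonality in $j$ and $j'$}

\begin{lem}\label{ortho}
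For fixed $r$ and $\ell$, and any coefficients $a_{j,j'}\ll1$, we have on a box
\[
\int\Big|\sum_{j,j'}a_{j,j'}W_2\,e(\Psi)\Big|^2\frac{dn}n\lle J_1J_2.
\]
\end{lem}

\begin{proof}
Open the square. Two pairs $(j,j')$ and $(i,i')$ give the phase $A\Xi(n)$, where
\[
\Xi(n)=\int_{ii'}^{jj'}\psi(n,\lambda)d\lambda+\mathcal E(n,j,j')-\mathcal E(n,i,i').
\]
Put $d=jj'-ii'$. By the divisor bound, $(j,j')$ and $d$ determine $(i,i')$ in $\lle1$ ways. Note that $\mathcal E=O^*(J)$.

Suppose first that $|d|\ge J/c$. Then $\Xi=O^*(|d|)$ and $|\partial^p\Xi|\gg|d|$. The first or second derivative test bounds the integral by $K^\epsilon(A|d|)^{-1/2}$. For each $(j,j')$, these terms contribute $\lle(J^3/A)^{1/2}\le1$.

Now let $|d|<J/c$, so that $\Xi=O^*(J)$. Cut the range of $\log n$ into $O(J)$ intervals of length $O(1/J)$, on each of which $\partial^p\Xi$ varies by at most $1/2$. Choose a point $n_0$ in each interval. If $|\partial^p\Xi(n_0)|\ge1$, the same tests bound the integral over that interval by $K^\epsilon A^{-1/2}$. For each $(j,j')$, these terms contribute $\lle J^2A^{-1/2}\le1$, by \eqref{cond}.

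We estimate the other terms trivially. It then suffices to show, for each $n_0$, that
\begin{equation}\label{count}
|\partial^p\Xi(n_0)|<1
\end{equation}
has $\lle J_1J_2$ solutions $(j,j',i,i')$. By Lemma \ref{phase}, any solution has $d\ll1+J_1J_2/J^2$. If $J_1J_2\le J^2$, the divisor bound finishes the proof.

Otherwise $J_2\gg J_1$ and $d\ll J_1J_2/J^2\ll J_1$. Fix $j$ and $i$, and confine $j'$ to one of $O(J_2/J_1)$ blocks of length $J_1$. Then $i'$ lies in an interval of length $O(J_1)$, and $\lambda$ in an interval of length $O(J_1^2)$. Over these ranges:
\begin{itemize}
\item $\partial^p\psi(n_0,\lambda)$ varies by $O(J_1/J_2)$, which is $O(1)$ after multiplication by $d$;
\item each term $\partial^p\mathcal E$ varies by $O(J_1^2/J^2)=O(1)$.
\end{itemize}
Thus $\partial^p\Xi(n_0)=\xi_1d+\xi_0+O(1)$, where $\xi_0$ and $\xi_1$ depend only on $n_0$, $j$, $i$ and the block, and $|\xi_1|\asymp1$. So \eqref{count} allows only $O(1)$ values of $d$.

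For each such $d$, the congruence $jj'\equiv d\pmod i$ has $O(\gcd(i,j))$ solutions $j'$ in the block, and $j'$ determines $i'$. The total number of solutions is therefore
\[
\ll\frac{J_2}{J_1}\sum_{|i|,|j|\asymp J_1}\gcd(i,j)\lle J_1J_2.\qedhere
\]
\end{proof}

We can now prove Proposition \ref{mustprove}. Split the sums over $j$ and $j'$ in \eqref{kernel} into $\lle1$ ranges as above. A range of sizes $J_1$, $J_2$ occurs only for $0<|\ell|\ll J_1J_2H_2$, and each $\ell$ has $\lle1$ divisors $r$. By Cauchy--Schwarz and Lemma \ref{ortho},
\begin{equation}\label{HS}
\sum_{\ell\ne0}\int|\mathcal K(n,\ell)|^2dn\lle\max_{J_1,J_2}\ J_1J_2H_2\cdot\frac{XJ_1J_2}{J_1J_2A}\ll\frac{XJ^3H_2}A.
\end{equation}

Choose $V_0$ in \S\ref{sec:shift} so that $\alpha=b$ at every argument occurring in $\Sigma$. Fourier inversion in $n$ gives
\[
\Sigma=\sum_{\ell\ne0}\int\mathcal A(\ell,\vartheta)\widehat{\mathcal K}(\vartheta,\ell)d\vartheta.
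\]
Since $\Psi=O^*(J^3A)$, we may truncate at $|\vartheta|\le\Theta=K^\epsilon J^3A/X$. Also $\ell\ll J^3H_2\le H_1\le X/R_1$, so Proposition \ref{var} applies with $\Lambda\asymp J^3H_2+\sqrt X$. Cauchy--Schwarz, Plancherel and \eqref{HS} yield
\[
|\Sigma|^2\lle\frac{X^2J^3H_2}A\Big(1+\frac{J^3A}S+\frac{J^6AH_2}{S^2}\Big).
\]
Inserting this in \eqref{step2}, we obtain
\[
\mathcal B^8\lle\frac1{J^4}+\frac{H_2}{A\rho^2J^3}+\frac{H_2}{S\rho^2}+\frac{J^3H_2^2}{S^2\rho^2}.
\]

By \eqref{RZ}, \eqref{Y}, \eqref{scales} and \eqref{lower},
\[
\frac{H_2}A=\frac mY\lle1,\qquad\frac1\rho\lle\frac YR,\qquad\frac{H_2}{S\rho}=\frac{Am}{R\sqrt K}\lle\frac{m^3\sqrt K}{R^3}\lle\frac{Y^3}{Z^7}.
\]
With $J$ as in \eqref{J}, it follows that
\[
\mathcal B^8\lle\frac{Y^8}{Z^8}+\frac{Y^2}{R^2}+\frac{Y^4}{RZ^7}+\frac1{Z^8}\lle\frac{Y^8}{Z^8},
\]
because $R\ge Z^6$ and $Y\gge1$. This proves Proposition \ref{mustprove}, and with it Theorems \ref{twist} and \ref{main}.

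\begin{thebibliography}{99}

\bibitem{Boot} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe, and G. Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, preprint, 2025.

\bibitem{BR99} J. Bernstein and A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. 150 (1999), 329--352.

\bibitem{BR02} J. Bernstein and A. Reznikov, \emph{Sobolev norms of automorphic functionals}, Int. Math. Res. Not. 2002, 2155--2174.

\bibitem{BR04} J. Bernstein and A. Reznikov, \emph{Estimates of automorphic functions}, Mosc. Math. J. 4 (2004), 19--37.

\bibitem{BJN} V. Blomer, S. Jana, and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023), 1173--1234.

\bibitem{BKY} V. Blomer, R. Khan, and M. Young, \emph{Distribution of mass of holomorphic cusp forms}, Duke Math. J. 162 (2013), 2609--2644.

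\bibitem{DLY} A. Dasgupta, W. H. Leung, and M. P. Young, \emph{The second moment of the $\mathrm{GL}_3$ standard $L$-function on the critical line}, preprint, 2024.

\bibitem{DFI} W. Duke, J. Friedlander, and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993), 1--8.

\bibitem{DI} W. Duke and H. Iwaniec, \emph{Bilinear forms in the Fourier coefficients of half-integral weight cusp forms and sums over primes}, Math. Ann. 286 (1990), 783--802.

\bibitem{EZ} M. Eichler and D. Zagier, \emph{The Theory of Jacobi Forms}, Birkh\"auser, 1985.

\bibitem{Gallagher} P. X. Gallagher, \emph{The large sieve}, Mathematika 14 (1967), 14--20.

\bibitem{Good} A. Good, \emph{Cusp forms and eigenfunctions of the Laplacian}, Math. Ann. 255 (1981), 523--548.

\bibitem{HB} D. R. Heath-Brown, \emph{A new form of the circle method, and its application to quadratic forms}, J. Reine Angew. Math. 481 (1996), 149--206.

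\bibitem{Huang} B. Huang, \emph{On the Rankin--Selberg problem}, Math. Ann. 381 (2021), 1217--1251.

\bibitem{HSZ} B. Huang, Q. Sun, and H. Zhang, \emph{Analytic twists of $\mathrm{GL}_2\times\mathrm{GL}_2$ automorphic forms}, Math. Nachr. 296 (2023).

\bibitem{Jutila} M. Jutila, \emph{The additive divisor problem and its analogs for Fourier coefficients of cusp forms. II}, Math. Z. 225 (1997), 625--637.

\bibitem{KPY} E. M. K\i ral, I. Petrow, and M. P. Young, \emph{Oscillatory integrals with uniformity in parameters}, J. Th\'eor. Nombres Bordeaux 31 (2019), 145--159.

\bibitem{KV} H. T. Koelink and J. Van der Jeugt, \emph{Convolutions for orthogonal polynomials from Lie and quantum algebra representations}, SIAM J. Math. Anal. 29 (1998), 794--822.

\bibitem{Munshi} R. Munshi, \emph{The circle method and bounds for $L$-functions---III: $t$-aspect subconvexity for $\mathrm{GL}(3)$ $L$-functions}, J. Amer. Math. Soc. 28 (2015), 913--938.

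\bibitem{Rankin} R. A. Rankin, \emph{Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions. II}, Proc. Cambridge Philos. Soc. 35 (1939), 357--372.

\bibitem{Selberg40} A. Selberg, \emph{Bemerkungen \"uber eine Dirichletsche Reihe, die mit der Theorie der Modulformen nahe verbunden ist}, Arch. Math. Naturvid. 43 (1940), 47--50.

\bibitem{Selberg65} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8, Amer. Math. Soc., 1965, 1--15.

\bibitem{Szego} G. Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

\end{thebibliography}

\end{document}
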